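\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{TRtheorem}{Topological Rigidity Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\def\cB{\mathcal{B}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\IR{\mathbb{R}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\wt{\widetilde}
\def\Int{\operatorname{int}}
\def\sgn{\operatorname{sgn}}

\begin{document}

\title{Topological Rigidity for Sinai Billiards\\ with Infinite Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Topological Rigidity Theorem: a planar Sinai table with infinite horizon is determined up to similarity, among all Sinai tables, by the topological conjugacy class of its collision map. Moreover, every conjugacy is induced by a similarity. No lengths of orbits are given, and the tables need not be analytic, symmetric, generic or close to each other.

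The main step is to show that a topological conjugacy automatically preserves the Liouville measure.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Notations}

How much of a billiard table can be read off from the motion inside it? Most results on this question take the lengths of periodic orbits as data. B\'alint, De Simoi, Kaloshin and Leguil \cite{BDKL} recovered the Lyapunov exponents of an open dispersing billiard from its marked length spectrum. The last three authors \cite{DKL} recovered the whole table when it is analytic, symmetric and non-degenerate. Chen, Kaloshin and Zhang \cite{CKZ} studied length-preserving deformations of piecewise analytic Bunimovich stadia; see \cite{Shi} for recent work on the standard stadium. Finamore and Leguil \cite{FL} proved that a Sinai table with finite horizon is determined by an enriched marked length spectrum.

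One can also discard the lengths and keep only the topological dynamics. A question attributed to Guillemin asks whether two convex tables with conjugate billiard maps must be similar. Kaloshin and Koudjinan \cite{KK} answered it for pairs of ellipses. For polygons, Duchin, Erlandsson, Leininger and Sadanand \cite{DELS} showed that the symbolic dynamics determines the table, apart from affine changes of right-angled ones.

For hyperbolic systems one would expect the opposite answer. Anosov systems are structurally stable, and all open dispersing billiards with a given number of obstacles and no eclipse have the same symbolic dynamics \cite{Mo}. To our knowledge, no dispersing table was known to be determined by its topological dynamics. We prove this for every table satisfying the two assumptions below.

\medskip
\noindent\textbf{Assumption I}

A \emph{Sinai table} is given by a lattice $\Gamma\subset\IR^2$ and a nonempty $\Gamma$-invariant family $\cB$ of pairwise disjoint compact convex \emph{scatterers}. Their boundaries are $C^\infty$ curves of positive curvature, and modulo $\Gamma$ there are finitely many of them, $B_1,\dots,B_m$. The table is
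\[
Q=\Big(\IR^2\setminus\bigcup_{B\in\cB}\Int B\Big)\Big/\Gamma .
\]

\noindent\textbf{Assumption II}

The table has \emph{infinite horizon}: some straight line misses every scatterer.

\medskip
These assumptions cover the classical example of a disc removed from a square torus.

Let $r$ be counter-clockwise arclength on the boundary of a scatterer. Let $\vp$ be the counter-clockwise angle from the normal pointing into $Q$ to the outgoing velocity. The space of collisions is a union of annuli,
\[
M=\bigsqcup_{i=1}^m M_i,\qquad M_i=\p B_i\times[-\pi/2,\pi/2],
\]
and $\p M$ consists of the rays tangent to the scatterers. The \emph{collision map} $T$ sends $z\in M$ to the next collision, tangential ones included. The segment between them is the \emph{flight} of $z$, of length $\tau(z)$.

A ray leaving a scatterer always meets a scatterer again: it is either dense modulo $\Gamma$ or returns to a translate of its base point. Thus $T$ is a bijection of $M$, although a discontinuous one. It preserves the Liouville measure $d\mu=\cos\vp\,dr\,d\vp$.

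Objects attached to a second table $\wt Q$ carry a tilde. A \emph{conjugacy} is a homeomorphism
\[
H:M\to\wt M\qquad\text{with}\qquad H\circ T=\wt T\circ H .
\]
A similarity of the plane that maps $\cB$ onto $\wt\cB$, and whose linear part maps $\Gamma$ onto $\wt\Gamma$, induces a conjugacy. We write $a\asymp b$ if $a/b$ lies between two positive constants. Constants may depend on $Q$, $\wt Q$ and $H$.

\subsection{Motivation and the Main Results}

The dispersing counterpart of Guillemin's question is the following.

\begin{center}
\emph{If two Sinai tables have conjugate collision maps, are they similar?}
\end{center}

\begin{TRtheorem}
Let $Q$ be a Sinai table with infinite horizon, and let $\wt Q$ be any Sinai table. Every conjugacy between their collision maps is induced by a similarity.
\end{TRtheorem}

For instance, the billiards around discs of different radii in the unit square torus are pairwise non-conjugate. Taking $\wt Q=Q$, the only homeomorphisms of $M$ commuting with $T$ are those induced by the finitely many isometries of the table.

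The theorem is the combination of two results. In both, $Q$ has infinite horizon and $H$ is a conjugacy.

\begin{theorem}\label{thm1}
The table $\wt Q$ has infinite horizon, and $H$ is bi-Lipschitz on some arc of an unstable manifold. Consequently $H$ carries $\mu/\mu(M)$ to $\wt\mu/\wt\mu(\wt M)$.
\end{theorem}

\begin{theorem}\label{thm2}
If $H_*\mu=\wt\mu$, then $H$ is induced by an isometry.
\end{theorem}

Our use of long orbits in a channel is partly inspired by Chen, Kaloshin and Zhang \cite[Section 7]{CKZ}. They unfold a stadium into a channel and follow orbits of length $\asymp n$ in it, which approach a gluing point at the explicit rate $1/n$. One such family says too little, so they play two families with different asymptotics against each other. A corridor of a Sinai table is such a channel. We study the tangent rays that leave the corridor at a small angle $t$. The unknown is now the conjugacy itself rather than a Taylor series.

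\begin{itemize}
\item In the \emph{past}, such a ray crosses the corridor in a flight of length $\asymp t^{-1}$. Its next two collisions into the past mark the tangent rays with a grid of mesh $\cO(t^{5/2})$. The spacings of this grid are comparable in all tables, so $H$ is bi-Lipschitz on $\p M$ down to that scale (Proposition~\ref{prop:past}).

\item In the \emph{future}, the ray first grazes a scatterer, and its flight across the corridor has length only $\asymp t^{-1/2}$. We find an interval of such rays, of length at least $t^{2+o(1)}$, which the dynamics of both tables magnifies to unit size with bounded distortion (Proposition~\ref{prop:future}).

\item Since $5/2>2$, the magnified grid becomes dense as $t\to0$. This gives Theorem~\ref{thm1}.

\item For Theorem~\ref{thm2}, we show that the direction of the image line is monotone along every pencil of lines. Hence $H$ is differentiable almost everywhere, and a convexity inequality shows that it preserves angles.
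\end{itemize}

The last inequality adapts Croke's argument for non-positively curved surfaces \cite{Cr}; compare Otal \cite{Ot} and, for billiards, \cite{FL}. That tangencies create invariants of topological conjugacy goes back to Palis \cite{Pa}. Magnifying small-scale regularity by the dynamics is a familiar device, see e.g.\ \cite{SS}. The passage from flights of length $n$ to flights of length $\sqrt n$ is well known in the statistical theory of corridors \cite{Bl,SV}.

Assumption II is essential to our proof. We do not know whether the theorem holds for tables with finite horizon.

\bigskip
\noindent\textbf{Plan of the paper:}
Section~\ref{sec:dyn} collects the facts on dispersing billiards that we need. Section~\ref{sec:corr} describes the orbits in a corridor, and Section~\ref{sec:tangent} treats the past and the future of tangent rays. Theorem~\ref{thm1} is proved in Section~\ref{sec:thm1}. Section~\ref{sec:dir} studies the direction of the image line. Section~\ref{sec:thm2} proves Theorem~\ref{thm2} and the Topological Rigidity Theorem.

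\section{The Billiard Dynamics}\label{sec:dyn}

\subsection{The Collision Map and Its Differential}

Let $\psi(r)$ be the direction of the normal pointing into $Q$, so that $\kappa=\psi'>0$ is the curvature. The outgoing and incoming directions at a collision are
\begin{equation}\label{eq:theta}
\theta=\psi+\vp,\qquad \theta^-=\psi+\pi-\vp \pmod{2\pi}.
\end{equation}
Thus $\theta^-\circ T=\theta$, and $\theta=\theta^-$ on $\p M$. The time reversal $\iota(r,\vp)=(r,-\vp)$ satisfies $\iota T\iota=T^{-1}$.

We describe a variation of a ray by its displacement $\xi$ to the left and its rotation $\eta$. At a collision,
\begin{equation}\label{eq:xieta}
(\xi,\eta)=
\begin{cases}
(\cos\vp\,dr,\ \kappa\,dr+d\vp)&\text{for the outgoing ray},\\
(-\cos\vp\,dr,\ \kappa\,dr-d\vp)&\text{for the incoming ray}.
\end{cases}
\end{equation}
Travelling a distance $s$ replaces $(\xi,\eta)$ by $(\xi+s\eta,\eta)$. Note that $\xi\wedge\eta=\cos\vp\,dr\wedge d\vp$ for the outgoing ray.

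Call $z$ \emph{regular} if $z$ and $Tz$ lie in $\Int M$. The components of the set of regular points are the \emph{cells}. On a cell, $T$ is a diffeomorphism onto its image and preserves the area form. A conjugacy maps $\p M$ to $\p\wt M$, and hence cells to cells.

\subsection{Wave Fronts and Singularity Curves}

A \emph{diverging front} is a smooth curve in $M$ along which $\eta\ne0$ and $R:=\xi/\eta\ge0$. Its rays focus at distance $R$ behind the collision. Intervals of $\p M$ are diverging fronts with $R=0$. If the next collision is not tangential, and we mark it by the index $1$, then \eqref{eq:xieta} gives
\begin{equation}\label{eq:front}
\frac{d\theta_1}{d\theta}=-\Big(1+\frac{2\kappa_1(R+\tau)}{\cos\vp_1}\Big),
\qquad
\frac1{R_1}=\frac1{R+\tau}+\frac{2\kappa_1}{\cos\vp_1}.
\end{equation}
In particular the image is a diverging front with $R_1\le\cos\vp_1/(2\kappa_1)$.

Let $\cS^{+}=\bigcup_{k\ge1}T^{-k}\p M$ and $\cS^-=\bigcup_{k\ge1}T^{k}\p M$. Given an interval $J\subset\p M$ and $k\geq 1$, we call $T^{-k}J$ a \emph{forward arc} if $T^{-1}J,\dots,T^{-k}J\subset\Int M$. \emph{Backward arcs} $T^kJ$ are defined in the same way. By \eqref{eq:front} and time reversal, $\theta$ is strictly monotone along each arc. Whether it increases or decreases with the direction of the rays in $J$ depends only on $k$ and on the type of the arc.

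We use the following standard facts, which hold for finite and infinite horizon. See \cite[Chapter 4]{CM} for (F1) and (F2), and \cite{Si}, \cite{Ch}, \cite[Chapters 5--7]{CM} for (F3).

\begin{itemize}
\item[(F1)] The sets $\cS^\pm$ are dense in $M$, and singularity curves can be continued. Namely, let $U\subset\Int M$ be a small closed rectangle. Through each point of $\cS^+\cap U$ passes a curve that reaches $\p U$ in both directions, is a graph over $\theta$, and consists of finitely many forward arcs and their endpoints. The same holds for $\cS^-$ and backward arcs.

\item[(F2)] Let $W$ be a non-degenerate arc with $T^{-k}W\subset\Int M$ for all $k\ge0$. Then $W$ lies in an unstable manifold. This is a smooth curve with $d\vp/dr\asymp1$, so $\theta$ is a bi-Lipschitz parameter on it.

\item[(F3)] The measure $\mu$ is ergodic. If $m_W$ is normalized arclength on an arc of an unstable manifold, then $\frac1n\sum_{k<n}T^k_*m_W$ converges weakly to $\mu/\mu(M)$.
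\end{itemize}

\section{Analysis of the Corridor Orbits}\label{sec:corr}

\subsection{Corridors and Long Cells}

A \emph{corridor} is a closed strip of width $w>0$ whose interior misses the scatterers and whose two sides touch scatterers. We recall the usual picture; see \cite{Bl,SV} and \cite[Chapter 4]{CM}.

Modulo $\Gamma$ there are finitely many corridors, all with rational directions. The \emph{contact points} with scatterers form a periodic sequence on each side. A \emph{corridor point} is an element of $\p M$ based at a contact point and directed along the corridor. There are finitely many, and each is periodic under $T$.

Every sufficiently long flight crosses a corridor. It begins and ends within $\cO(\tau^{-1/2})$ of corridor points on opposite sides. In particular, two consecutive long flights cross the same corridor, one after the other in opposite senses.

For a ray leaving a scatterer near a corridor point, let its \emph{slope} $t$ be the angle it makes with the corridor, counted positive if the ray heads towards the opposite side.

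Let $a,b$ be contact points on opposite sides, with $n=|b-a|$ large. The regular collisions flying from the scatterer at $a$ to the scatterer at $b$ form a single cell $D(a,b)$, which we call a \emph{long cell}. In the space of lines it is a curvilinear quadrilateral, bounded by the tangents to these two scatterers and to their neighbours on the way. On it,
\begin{equation}\label{eq:cell}
\tau=n+\cO(1),\qquad t=\frac wn\Big(1+\cO\Big(\frac1n\Big)\Big).
\end{equation}

\subsection{Fronts Crossing a Corridor}

A \emph{crossing front} is a diverging front based near a contact point, with $R\le 1/(2\min\kappa)$ and small slopes $t>0$, such that at the base of the ray of slope $t$ the boundary makes an angle at most $t$ with the corridor. We parametrize it by $t$.

Its rays that are tangent to scatterers of the opposite side cut it into open arcs. An arc is \emph{complete} if it is bounded by two such rays. We write $t'$ for the slope after the next reflection.

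\begin{lemma}\label{lem:cross}
Let $W$ be a crossing front based near $a$.
\begin{itemize}
\item[(a)] A complete arc with slopes $\asymp t$ has parameter length $\asymp t^2$. If the slopes of $W$ cover $[w/(2n),2w/n]$, where $n=|b-a|$ is large and $b$ lies ahead, then $W$ contains a complete arc in $D(a,b)$.

\item[(b)] At the next collision,
\begin{equation}\label{eq:deriv}
\cos\vp_1=\sin\frac{t+t'}2,\qquad
\Big|\frac{dt'}{dt}\Big|=1+\frac{2\kappa_1(R+\tau)}{\cos\vp_1}\asymp\frac1{t(t+t')}.
\end{equation}
On a complete arc, $t'$ increases with $t$, from the value $-t$ at one end to a value $t'_{\max}\asymp\sqrt t$ at the other. The reflected rays with $t'\ge t$ form a crossing front.

\item[(c)] A ray of a complete arc with $0\le t'\le t'_{\max}/2$ passes at distance at least $ct$ from all scatterers other than the two at its ends.
\end{itemize}
\end{lemma}

\begin{proof}
Choose coordinates in which the corridor is $0\le Y\le w$ and the rays move up and to the right. The base points lie within $\cO(t^2)$ of $Y=0$. So the rays clear the other scatterers of the lower side by at least $ct$.

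Let $X(t)$ be the abscissa at which the ray meets $Y=w$, after travelling a distance $\ell\asymp1/t$. Then
\[
-X'(t)=\frac{R+\ell}{\sin t}\asymp t^{-2}.
\]
Near an upper contact point, with abscissa $b$, the boundary is
\[
Y=w+\tfrac12\kappa(b)(X-b)^2+\cO(|X-b|^3).
\]
A ray tangent to it has $X(t)=b+\cO(t)$. Between the tangencies at two consecutive contact points $b^-<b$, the rays hit the scatterer at $b$, and $X(t)$ varies by $b-b^-+\cO(t)\asymp1$. Together with \eqref{eq:cell}, this proves (a).

Let $-\beta$ be the inclination of the boundary at the point hit. Then $t'=t+2\beta$, and the ray meets the boundary at the angle $t+\beta=(t+t')/2$. With \eqref{eq:front}, this gives \eqref{eq:deriv}. At the end of the arc where the ray is tangent to the scatterer at $b$, we have $\beta=-t$ and $t'=-t$. Equating the heights of the ray and the boundary gives
\begin{equation}\label{eq:beta}
\frac{\beta^2}{2\kappa(b)}=t\,\big(b-X(t)\big)+o(t).
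\end{equation}
At the other end $b-X(t)=b-b^-+\cO(t)$, so $t'_{\max}\asymp\sqrt t$. If $t'\ge t$, then $0\le\beta\le t'$, and the reflected front is a crossing front. This proves (b).

Finally, if $0\le t'\le t'_{\max}/2$, then \eqref{eq:beta} gives $b-X(t)\le(\frac14+o(1))(b-b^-)$. So the ray passes below the contact point $b^-$ at distance at least $ct$. This proves (c).
\end{proof}

Near a corridor point $z_*$, we parametrize $\p M$ by the signed slope $t$. The two sides of $z_*$ behave differently.

\begin{lemma}\label{lem:sides}
The tangent rays with small $t>0$ form a crossing front. Those with small $t<0$ hit the next scatterer on the same side of the corridor. After reflection they form a crossing front, with slopes $t'\asymp|t|^{1/2}$ and $|dt'/dt|\asymp1/t'$.
\end{lemma}

\begin{proof}
The first claim is the definition. If $t<0$, the ray reaches the abscissa of the next contact point at depth $\asymp|t|$ outside the corridor. As in \eqref{eq:beta}, it hits that scatterer where the boundary has inclination $\beta\asymp|t|^{1/2}$, and $t'=|t|+2\beta$. In \eqref{eq:front} we now have $R=0$, $\tau\asymp1$ and $\cos\vp_1\asymp t'$.
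\end{proof}

\subsection{The Action of a Conjugacy on Long Cells}

\begin{lemma}\label{lem:long}
A conjugacy $H$ maps the corridor points of $Q$ onto those of $\wt Q$. Near each of them it acts on slopes of tangent rays by an increasing homeomorphism $\sigma$ with $\sigma(0)=0$. It maps sufficiently long cells to long cells, and $\wt\tau\circ H\asymp\tau$ on them.
\end{lemma}

\begin{proof}
The set $Z=\{z\in\p M:Tz\in\p M\}$ is mapped onto $\wt Z$. Two scatterers have only four common tangents, so $Z$ is locally finite wherever $\tau$ is locally bounded. By Lemmas~\ref{lem:cross} and~\ref{lem:sides}, $Z$ accumulates at each corridor point, and only from the side $t>0$. This proves the first two claims.

Enumerate the intervals of $\p M\setminus Z$ accumulating at a corridor point $z_*$ in their natural order. Then $H$ maps the $k$-th interval to the $(k+k_0)$-th interval at $Hz_*$, for a fixed $k_0$ and all large $k$. Exactly one cell borders the $k$-th interval, and it is a long cell with $\tau\asymp k$. Every sufficiently long cell arises in this way from one of the finitely many corridor points.
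\end{proof}

\section{Analysis of the Tangent Rays}\label{sec:tangent}

Fix a conjugacy $H$ and a corridor point $z_*$, and let $\sigma$ be given by Lemma~\ref{lem:long}.

\subsection{The Grid Defined by the Past}

\begin{proposition}\label{prop:past}
There is $C_0$ such that, for small $t_1,t_2$ of the same sign,
\[
|t_1-t_2|\ge C_0\max(|t_1|,|t_2|)^{5/2}
\quad\Longrightarrow\quad
|\sigma(t_1)-\sigma(t_2)|\asymp|t_1-t_2| .
\]
\end{proposition}

\begin{proof}
Consider positive slopes first. We shall partition the small positive slopes into intervals $P$ with
\begin{equation}\label{eq:grid}
|P|\le Ct^{5/2}\quad\text{for } t\in P,\qquad |\sigma(P)|\asymp|P| .
\end{equation}
This suffices. If $C_0$ is large, the intervals contained in $[t_1,t_2]$ cover at least half of it, and those meeting it have total length at most $2|t_1-t_2|$.

Let $J$ be a complete arc of the front of tangent rays, and let $t$ denote one of its slopes. By Lemma~\ref{lem:long}, $\sigma(J)$ is a complete arc with slopes $\wt t\asymp t$. The end at which $t'$ is negative is the one nearer to the corridor point, in both tables. So these ends correspond.

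Cut $J$ at all points where $t'\ge t^{3/4}$ and the reflected ray is tangent to a scatterer across the corridor. By Lemma~\ref{lem:cross}, the resulting pieces are of three kinds.

\begin{itemize}
\item On the first piece $P_0$, the slope $t'$ runs from $-t$ to a value $\asymp t^{3/4}$. Integrating $|dt/dt'|\asymp t(t+t')$ gives $|P_0|\asymp t\cdot t^{3/2}=t^{5/2}$.

\item Each middle piece $P$ is reflected onto a complete arc, with slopes $t'\le C\sqrt t$. Hence $|P|\asymp t\,t'\cdot (t')^2\le Ct^{5/2}$.

\item The last piece is reflected into a single long cell. By \eqref{eq:cell}, its length is $\cO(t\,(t')^3)$. We join it to the preceding piece.
\end{itemize}

Now pass to the second table. The cut points are characterized by tangency at the second collision, so they are mapped to points of the same kind. By Lemma~\ref{lem:long} and \eqref{eq:cell}, the reflected slopes satisfy $\wt t'\asymp t'$ on the middle and last pieces, and hence at the far end of $P_0$. So the same computations apply to $\sigma(P_0)$ and $\sigma(P)$, and give comparable lengths. This proves \eqref{eq:grid}.

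For negative slopes, note that $\wt\iota\circ H\circ\iota$ is also a conjugacy. The map $\iota$ turns the tangent ray of slope $t<0$ at $z_*$ into the tangent ray of slope $|t|$ at the corridor point $\iota z_*$. Apply the first part there.
\end{proof}

\subsection{The Escape from the Corridor in the Future}

The \emph{distortion} of a monotone function on an interval is the ratio of the supremum to the infimum of the absolute value of its derivative.

\begin{proposition}\label{prop:future}
There are compact sets $K_1,K_2,\dots$ of regular points and, for large even $N$, numbers $n_N\to\infty$ and intervals $I_N\subset\p M$ of tangent rays near $z_*$, with the following properties.
\begin{itemize}
\item[(a)] On $I_N$ the slopes are negative and $|t|\asymp n_N^{-2}$. Moreover, $|I_N|\ge n_N^{-4-o(1)}$.

\item[(b)] The curve $W_N=T^{N+1}I_N$ is a diverging front on which $\theta$ ranges over an interval of length $\asymp1$. Also $T^{-i}W_N\subset K_i$ for $1\le i<N$.

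\item[(c)] As functions of the slope, $\theta\circ T^{N+1}$ on $I_N$ and $\wt\theta\circ\wt T^{N+1}$ on $H(I_N)$ have distortion bounded independently of $N$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $a$ be the contact point following that of $z_*$ on the same side, and let $b$ be a contact point on the opposite side. We choose long cells $D_0,D_1,\dots$, all travelled in the direction of $z_*$. For even $i$, the cell $D_i$ leads from $a$ to a $\Gamma$-translate of $b$. For odd $i$, it leads from $b$ to a $\Gamma$-translate of $a$. The distances $n_i$ between the two contact points are chosen so that
\[
n_{i+1}=(n_i/A)^2+\cO(1).
\]
We fix first $A$ and then $n_0$, both large. The sequence $n_i$ grows doubly exponentially.

By Lemma~\ref{lem:cross}(b), a complete arc in $D_{i+1}$ reflects into a front whose slopes cover the interval from $\cO(1/n_{i+1})$ to $t'_{\max}\ge c\,n_{i+1}^{-1/2}$. With our choice of $A$ and $n_0$, the interval $[w/(2n_i),2w/n_i]$ lies in this range and below $t'_{\max}/2$. By Lemma~\ref{lem:cross}(a), the reflected front contains a complete arc in $D_i$.

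By Lemma~\ref{lem:sides}, the tangent rays with $t<0$ reflect into a front containing a complete arc in $D_N$. By induction we obtain an interval $I_N$ such that
\[
TI_N\subset D_N,\quad T^2I_N\subset D_{N-1},\quad\dots,\quad T^{N+1}I_N=W_N\subset D_0,
\]
where $W_N$ is a complete arc. Lemma~\ref{lem:sides} also gives $|t|\asymp n_N^{-2}$ on $I_N$.

For $1\le i<N$, the flights of $T^{-i}W_N\subset D_i$ begin with $\cos\vp\asymp1/n_i$ and end with $\cos\vp\asymp1/n_{i-1}$, by \eqref{eq:deriv}. They clear all other scatterers by $c/n_i$, by Lemma~\ref{lem:cross}(c). So they lie in a compact set $K_i\subset D_i$ independent of $N$. This proves (b).

Let $t_i$ be the slope of the flight in $D_i$. The derivative of $\theta\circ T^{N+1}$ has absolute value $g_*\,g_N\cdots g_1$, where $g_*\asymp n_N$ by Lemma~\ref{lem:sides}, and
\[
g_i=1+\frac{2\kappa_1(R+\tau)}{\sin\frac12(t_i+t_{i-1})}\asymp n_i\,n_{i-1}.
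\]
We estimate how much $g_i$ varies on $I_N$. By \eqref{eq:cell}, the quantities $R+\tau$, $t_i$ and $t_{i-1}$ vary by factors $1+\cO(1/n_{i-1})$. So does $\kappa_1$, because the collision is within $\cO(1/n_{i-1})$ of a contact point. Since $\sum1/n_i<\infty$, the distortion is bounded.

This argument used only Lemma~\ref{lem:sides} and the fact that consecutive flights lie in long cells of lengths $\asymp n_i$. By Lemma~\ref{lem:long}, it applies equally to $H(I_N)$ and the cells $H(D_i)$. This proves (c).

Finally, $n_{i-1}\le C\sqrt{n_i}$ gives $n_{N-k}\le C^2n_N^{2^{-k}}$. Hence
\[
g_*\,g_N\cdots g_1\le C_1^N\,n_N^2\prod_{k=1}^Nn_{N-k}^2\le C_2^N\,n_N^4 .
\]
As $N=\cO(\log\log n_N)$, we have $C_2^N=n_N^{o(1)}$. Together with (b), this proves (a).
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec:thm1}

By Lemma~\ref{lem:long}, the table $\wt Q$ has corridor points, so its horizon is infinite. From now on we write
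\[
\Theta=\wt\theta\circ H .
\]

Parametrize the fronts $W_N$ of Proposition~\ref{prop:future} by $\theta$. They are uniformly Lipschitz, because $|dr/d\theta|=R/\cos\vp\le1/(2\kappa)$. So a subsequence converges uniformly to a non-degenerate arc $W$.

The map $T$ is a homeomorphism near each compact set $K_i$. Therefore $T^{-i}W\subset K_i$ for all $i\ge1$, and $W\subset TK_1\subset\Int M$. By (F2), $W$ lies in an unstable manifold, and so does $H(W)$. In particular the lengths $|\theta(W_N)|$ and $|\Theta(W_N)|$ of the ranges of $\theta$ and $\Theta$ converge to positive limits along the subsequence.

Take distinct points $z,z'\in W$, and approximate them by $z_N,z_N'\in W_N$. Let $u_N,u'_N$ be the slopes of their preimages in $I_N$. By Proposition~\ref{prop:future}(c),
\[
\frac{|u_N-u_N'|}{|I_N|}\asymp|\theta(z_N)-\theta(z_N')|,
\qquad
\frac{|\sigma(u_N)-\sigma(u_N')|}{|\sigma(I_N)|}\asymp|\Theta(z_N)-\Theta(z_N')|,
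\]
with constants independent of $z,z'$ and $N$.

The first relation and Proposition~\ref{prop:future}(a) give $|u_N-u'_N|\ge n_N^{-4-o(1)}$ as $N\to\infty$. The threshold in Proposition~\ref{prop:past} is only $\cO(n_N^{-5})$. So for large $N$ that proposition applies both to $u_N,u_N'$ and to the endpoints of $I_N$. The two left-hand sides above are then comparable. In the limit,
\[
|\Theta(z)-\Theta(z')|\asymp|\theta(z)-\theta(z')|\qquad\text{for all } z,z'\in W .
\]
By (F2), $H$ is bi-Lipschitz on $W$.

It follows that $H_*m_W\le C\,m_{H(W)}$. Push this inequality forward by $\wt T^k$, average over $k$, and use (F3) in both tables. Since $H$ is continuous, we get $H_*\mu\le C'\wt\mu$. The measure $H_*\mu$ is $\wt T$-invariant and $\wt\mu$ is ergodic, so the two are proportional. \qed

\section{Analysis of the Direction Function $\Theta$}\label{sec:dir}

This section uses only that $H$ is a conjugacy and that $Q$ has a corridor.

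\subsection{Orientation}

The map $H$ sends each annulus $M_i$ onto an annulus of $\wt M$. Put $\eps_i=1$ if it preserves the direction of $r$ on the boundary circles, and $\eps_i=-1$ otherwise. Put $\delta_i=1$ if it maps $\{\vp=\pi/2\}$ to $\{\wt\vp=\pi/2\}$, and $\delta_i=-1$ otherwise. It preserves the orientation of $M_i$ exactly when $\eps_i\delta_i=1$.

Note that $\theta$ increases with $r$ on $\p M$. A tangent ray has its scatterer on the left when $\vp=\pi/2$, and on the right when $\vp=-\pi/2$.

\begin{lemma}\label{lem:orient}
We have $\eps_i=\delta_i$ for all $i$, so $H$ preserves orientation. If an orbit is tangent to both $B_i$ and $B_j$, then $\eps_i=\eps_j$.
\end{lemma}

\begin{proof}
Let $z\in\p M_i$ and $T^kz\in\p M_j$, with no tangency in between. Move $z$ along $\p M$ so that $\theta$ increases. By \eqref{eq:front}, the ray arriving at $T^kz$ is displaced to the left if $k$ is odd, and to the right if $k$ is even.

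If the ray is displaced towards $B_j$, it hits $B_j$ near $T^kz$. If it is displaced away, its next collision is transversal, or nearly tangential with a scatterer on its other side. That collision stays away from $T^kz$ in $M$.

Thus $T^k|_{\p M}$ is continuous at $z$ from exactly one side, which has the sign $(-1)^{k-1}\sgn\vp(T^kz)$. The same rule holds in $\wt Q$, and $H$ preserves one-sided continuity. Hence
\begin{equation}\label{eq:signs}
\eps_i=\delta_j .
\end{equation}

Apply this to a corridor point $z$, with $k=1$. The scatterers at $z$ and $Tz$ lie on the same side of the ray. By Lemma~\ref{lem:long}, the same is true at $Hz$ and $\wt THz$. So $\delta_i=\delta_j$, and \eqref{eq:signs} gives $\eps_i\delta_i=1$ for this $i$.

Since $T$ and $\wt T$ preserve orientation on cells, the orientation sign of $H$ is a $T$-invariant function. By ergodicity it is constant, so $\eps_i=\delta_i$ for all $i$. The last claim follows by applying \eqref{eq:signs} to consecutive tangencies of the orbit.
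\end{proof}

For $z\in\cS^+\cup\cS^-$, let $d(z)$ be the common value of $\eps_i$ over the scatterers to which the orbit of $z$ is tangent. The map $H$ sends forward and backward arcs to arcs of the same type with the same $k$. Hence along each arc $\Theta$ is a strictly increasing function of $\theta$ if $d=1$, and a strictly decreasing one if $d=-1$.

\subsection{Monotonicity along Pencils}

We identify collisions near a regular point with the oriented lines that carry their flights. A \emph{pencil} is a family of such lines through a fixed point, its \emph{centre}. We parametrize it by $\theta$.

\begin{lemma}\label{lem:mono}
Replace $\wt Q$ by its mirror image if necessary. Then $\eps_i=\delta_i=1$ for all $i$. Moreover, each regular point $z_0$ has a neighbourhood in which $\Theta$ is strictly increasing along every pencil whose centre is close enough to the closed flight segment of $z_0$.
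\end{lemma}

\begin{proof}
Write a line as $\{x:\langle x,e_\theta^\perp\rangle=p\}$, where $e_\theta$ is its direction and $e_\theta^\perp$ its left normal. A curve $p=p(\theta)$ of lines focuses at the point with coordinate $\langle x,e_\theta\rangle=-p'(\theta)$. Let the flight of $z_0$ occupy the coordinates $[s_0,s_1]$.

By \eqref{eq:front}, backward arcs near $z_0$ focus behind the initial collision, at a distance between two positive constants. By time reversal, forward arcs focus beyond the final collision in the same way. So there are $c,C>0$ such that, in a small rectangle $U$ around $z_0$,
\begin{equation}\label{eq:cones}
\begin{aligned}
-p'&\in[s_1+2c,\,C]&&\text{on forward arcs},\\
-p'&\in[-C,\,s_0-2c]&&\text{on backward arcs}.
\end{aligned}
\end{equation}
Pencils centred within $c$ of the flight have $-p'$ strictly between these two ranges, if $U$ is small. Analogous bounds hold near $Hz_0$.

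Take curves $C^\pm=\{p=p^\pm(\theta)\}$ as in (F1), through points of $\cS^\pm$ very close to $z_0$. They cross at a single point $\zeta$ near $z_0$.

The orbit of a common endpoint of two arcs of $C^\pm$ is tangent to the scatterers of both arcs. So $d$ has a constant value $d^\pm$ on $C^\pm$, and $\Theta$ is strictly monotone along $C^\pm$ with the sign $d^\pm$. Thus $H(C^\pm)$ are graphs over $\wt\theta$ obeying the analogue of \eqref{eq:cones}. Since $H$ preserves the cyclic order of the four half-curves at $\zeta$, we get $d^+=d^-$.

The curves $C^+$ and $C^-$ were chosen independently. Hence $d$ is constant on all singular points near $z_0$, and it extends to a locally constant function on the regular set. This function is $T$-invariant, so it is constant by ergodicity. Every scatterer has tangent orbits through regular points, so all the $\eps_i$ are equal. A mirror reflection of $\wt Q$ acts by $(\wt r,\wt\vp)\mapsto(-\wt r,-\wt\vp)$, and we may therefore assume $\eps_i=\delta_i=d=1$.

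Now let $z_1,z_2$ be points near $z_0$ on one of our pencils, with $\theta(z_1)<\theta(z_2)$. Since $\cS^\pm$ are dense, we can choose $C^\pm$ so that $\zeta$ is as close as we like to the midpoint of the pencil arc from $z_1$ to $z_2$. By \eqref{eq:cones}, $z_2$ then lies in the sector
\[
\theta>\theta(\zeta),\qquad p^+(\theta)<p<p^-(\theta).
\]
This is the only sector at $\zeta$ bounded by both half-curves along which $\theta$ increases. Near $z_0$, it is therefore mapped into the sector at $H\zeta$ bounded by both half-curves along which $\wt\theta$ increases. Hence $\Theta(z_2)>\Theta(\zeta)$. In the same way $\Theta(z_1)<\Theta(\zeta)$.
\end{proof}

We keep the normalization of Lemma~\ref{lem:mono} from now on.

\subsection{The Degree of $\Theta$}

Let $S^1=\IR/2\pi\mathbb Z$. If $x$ lies on the closed flight segment of $z$ and $\theta=\theta(z)$, put $\Theta(x,\theta)=\Theta(z)$. This is unambiguous. Indeed, if $Tz$ is tangential then so is $HTz$, and $\Theta(Tz)=\wt\theta^-(HTz)=\Theta(z)$.

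\begin{lemma}\label{lem:degree}
The function $\Theta$ extends to a continuous map $Q\times S^1\to S^1$. For each $x\in\Int Q$, the map $\Theta(x,\cdot)$ is increasing and has degree one.
\end{lemma}

\begin{proof}
So far $\Theta$ is undefined only on the lines inside corridors. Fix a corridor and a direction along it. The corridor points on one side form an orbit of tangential collisions, so $\Theta$ is constant on them.

The constants for the two sides agree. To see this, take longer and longer flights $z_n$ across the corridor, and pass to the limit in $\Theta(z_n)=\wt\theta^-(HTz_n)$. Assign this common value to all vectors in the corridor with the given direction.

For continuity, let $(x_n,\theta_n)\to(x,\theta)$ lie on flights $z_n\to z$. If the flights have bounded length, then $x$ is reached from $z$ through tangential collisions only. If their lengths tend to infinity, then $(x,\theta)$ runs along a corridor and $z$ is one of its corridor points. In both cases $\Theta(x,\theta)=\Theta(z)=\lim\Theta(z_n)$. Sequences of vectors running along a corridor cause no difficulty.

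For $x\in\Int Q$, the line through $x$ lies on a regular flight for all directions outside a countable closed set. By Lemma~\ref{lem:mono} and continuity, $\Theta(x,\cdot)$ is increasing.

Since $Q$ is connected, we may compute the degree at a point $x\in\p Q$. As $\vp$ runs from $-\pi/2$ to $\pi/2$ at $x$, the angle $\wt\vp\circ H$ also goes from $-\pi/2$ to $\pi/2$, because $\delta_i=1$. Let $\Delta$ be the total change of $\wt\psi\circ H$ along this path. By \eqref{eq:theta}, $\Theta$ increases by $\pi+\Delta$ over the outgoing directions at $x$. The incoming directions traverse the same path backwards and contribute $\pi-\Delta$. The sum is $2\pi$.
\end{proof}

\section{Proof of the Topological Rigidity Theorem}\label{sec:thm2}

\subsection{Reduction of the Topological Rigidity Theorem}

Rescale $\wt Q$ so that the two tables have the same perimeter. Then $\mu(M)=\wt\mu(\wt M)$, and Theorem~\ref{thm1} gives $H_*\mu=\wt\mu$. So it remains to prove Theorem~\ref{thm2}. For the rest of the paper we assume $H_*\mu=\wt\mu$.

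\subsection{The Area Inequality}

\begin{lemma}\label{lem:diff}
The map $H$ is differentiable almost everywhere, and $DH$ preserves the area form $\xi\wedge\eta$.
\end{lemma}

\begin{proof}
Near a regular point, describe a line by its intersections with two short segments that cross the flight. Each coordinate curve is a pencil. By Lemma~\ref{lem:mono}, $\Theta$ is monotone in each of the two variables. Such a function is differentiable almost everywhere \cite{CC}.

The same then holds for $\wt\theta^-\circ H=\Theta\circ T^{-1}$. By \eqref{eq:theta}, the pair $(\wt\theta,\wt\theta^-)$ is a smooth local coordinate system on $\wt M$. So $H$ is differentiable almost everywhere.

At a point of differentiability of a homeomorphism, the absolute value of the Jacobian is the limiting ratio of the measure of the image of a small ball to that of the ball \cite[Theorem 7.24]{Ru}. This ratio equals $1$, and the sign is positive by Lemma~\ref{lem:orient}.
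\end{proof}

For almost every $(x,\theta)$, put $j(x,\theta)=\p_\theta\Theta(x,\theta)$. We write $|Q|$ for the area of $Q$.

\begin{proposition}\label{prop:area}
Almost everywhere $j>0$, and
\[
\int_Q\int_{S^1}j^{-2}\,d\theta\,dx\le2\pi|\wt Q| .
\]
\end{proposition}

\begin{proof}
Let $z$ be a regular point at which $H$ is differentiable. In the coordinates $(\xi,\eta)$, the pencil centred at distance $s$ along the flight has the tangent vector $(-s,1)$. Write
\[
DH(z)(-s,1)=\big(k(s),\,j(s)\big).
\]
Both components are affine in $s$, and $j(s)$ is the value of $j$ at the corresponding point of the flight.

By Lemma~\ref{lem:mono}, $j(s)\ge0$ on a neighbourhood of $[0,\tau]$. It does not vanish identically, since $DH$ is invertible. Hence $j>0$ on $[0,\tau]$.

The image of the pencil focuses at the signed distance $F(s)=-k(s)/j(s)$ along the line of $Hz$. Since $\det DH=1$, we have $F'=j^{-2}$.

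We compute $F$ at the two ends of the flight. Define, almost everywhere on $M$,
\[
\rho=\p_\vp(\wt r\circ H),\qquad j^+=\p_\vp(\wt\theta\circ H),\qquad j^-=-\p_\vp(\wt\theta^-\circ H).
\]
By \eqref{eq:xieta}, the pencils with $s=0$ and $s=\tau$ have the tangent vectors $\p_\vp$ at $z$ and $-\p_\vp$ at $Tz$. Thus $j^+(z)=j(0)$ and $j^-(Tz)=j(\tau)$, and so $j^\pm>0$ almost everywhere. Put
\[
F^\pm=-\frac{\rho\cos\wt\vp}{j^\pm},
\]
where $\wt\vp$, and below $\wt\kappa$, are evaluated at the image under $H$. Then \eqref{eq:xieta} gives
\[
F(0)=F^+(z),\qquad F(\tau)=\wt\tau(Hz)+F^-(Tz).
\]
By \eqref{eq:theta}, $j^+-j^-=2\wt\kappa\rho$. The dispersing property of $\wt Q$ now enters through the sign of
\[
F^+-F^-=\frac{2\wt\kappa\rho^2\cos\wt\vp}{j^+j^-}\ge0 .
\]
Therefore
\begin{equation}\label{eq:cob}
0\le\int_0^{\tau(z)}j(s)^{-2}\,ds\le\wt\tau(Hz)+F^-(Tz)-F^-(z).
\end{equation}

The function $F^-$ is finite almost everywhere, and by \eqref{eq:cob} the negative part of $F^-\circ T-F^-$ is integrable. Truncate $F^-$ at the levels $\pm L$. The resulting coboundaries have integral zero, and their positive and negative parts increase to those of $F^-\circ T-F^-$ as $L\to\infty$. Hence $\int(F^-\circ T-F^-)\,d\mu=0$.

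Finally, integrate \eqref{eq:cob} with respect to $\mu$. We have $ds\,d\mu=dx\,d\theta$, and the lines that never collide form a null set. For the same reason $\int\wt\tau\,d\wt\mu=2\pi|\wt Q|$. Since $H_*\mu=\wt\mu$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

By Lemma~\ref{lem:degree}, $\int_{S^1}j(x,\theta)\,d\theta\le2\pi$ for almost every $x$. Also $j^{-2}\ge3-2j$ for $j>0$, with equality only at $j=1$. Proposition~\ref{prop:area} gives
\[
2\pi|\wt Q|\ \ge\ \int_Q\int_{S^1}j^{-2}\,d\theta\,dx\ \ge\ \int_Q\int_{S^1}(3-2j)\,d\theta\,dx\ \ge\ 2\pi|Q| .
\]
The same argument applies to $H^{-1}$, since $\wt Q$ has infinite horizon. So $|Q|=|\wt Q|$, all these inequalities are equalities, and $j=1$ almost everywhere.

An increasing circle map of degree one whose derivative equals $1$ almost everywhere is a rotation. By continuity, $\Theta(x,\theta)=\theta+c(x)$ for all $x$ and $\theta$. As $\Theta$ is constant along flights and $Q$ is connected, $c$ is constant. After rotating $\wt Q$, we have
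\[
\wt\theta\circ H=\theta,\qquad \wt\theta^-\circ H=\theta^- .
\]
By \eqref{eq:theta}, $H$ preserves both $\vp$ and $\psi$. In these coordinates $d\mu=\kappa^{-1}\cos\vp\,d\psi\,d\vp$. So corresponding scatterers have the same curvature as a function of the normal direction. They are therefore translates of each other, and $H$ acts on each annulus by that translation.

It remains to see that one translation serves for all scatterers in the plane. Let $B\in\cB$, and let $B+v\in\wt\cB$ be a lift of the corresponding scatterer. Take a regular flight from $B$ to some $B'\in\cB$. Its image starts at the translate by $v$ of the initial point and has the same direction. It ends at the translate of the final point by some vector $v'$, where $B'+v'\in\wt\cB$.

Hence $v'-v$ is parallel to the flight. But $v'$ does not change when the flight is perturbed within its cell, while the direction does. So $v'=v$.

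Any two scatterers are joined by a chain of regular flights, obtained from a generic segment between them. Therefore $\cB+v\subset\wt\cB$, and translation by $v$ lifts $H$ on every scatterer. The same argument for $H^{-1}$ gives $\cB+v=\wt\cB$.

Since $H$ is well defined and injective, two scatterers are equivalent modulo $\Gamma$ exactly when their translates by $v$ are equivalent modulo $\wt\Gamma$. Thus $\Gamma=\wt\Gamma$. Undoing the rotation and the possible reflection, we see that $H$ is induced by an isometry. This proves Theorem~\ref{thm2}, and with it the Topological Rigidity Theorem. \qed

\end{document}
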